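\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\der}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
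\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Hecke operators and real monodromy]
{Hecke operators and differential operators\\ with real monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact Riemann surface of genus at least two. We prove the
conjecture of Etingof, Frenkel and Kazhdan that the Hecke operators on square
integrable half-densities on the moduli space of $PGL_N$-bundles over $X$ are
compact. These operators and the quantum Hitchin Hamiltonians have a common
orthonormal eigenbasis, and the eigenvalues are given by differential operators
of order $N$ on $X$ with real monodromy.

For $N=2$ we show that every such differential operator occurs exactly once on
each component of the moduli space. This establishes the analytic Langlands
correspondence for $PGL_2$ on $X$. For all $N$ we also prove that the reality
condition is transversal, and we express the norms of the Hecke operators
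through the Poincar\'e metric.
\end{abstract}

\maketitle

\section{Introduction}

The spectrum of the $\mathfrak{gl}_N$ Gaudin model has a geometric description.
Mukhin, Tarasov and Varchenko \cite{MTV} proved that the eigenlines of the Bethe
algebra are labelled by the Fuchsian differential operators of order $N$ on the
Riemann sphere with prescribed exponents and trivial monodromy. Using a positive
definite form, they deduced that for real data the conditions defining these
operators are transversal. The correspondence was extended to all simple Lie
algebras in \cite{R}.

On a compact Riemann surface $X$ of genus $g\ge2$, the Gaudin model is replaced
by the quantum Hitchin system \cite{H}, \cite{BD}. Its spectral problem was posed
by Teschner \cite{T} and by Etingof, Frenkel and Kazhdan \cite{EFK1},
\cite{EFK2}. The space of states consists of the square integrable
half-densities on the moduli space of $PGL_N$-bundles. In addition to the
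Hamiltonians there are integral operators, the Hecke operators, which go back to
\cite{BK1}, \cite{Ko}. The \emph{analytic Langlands correspondence} predicts the
following.
\begin{enumerate}
\item[(A)] The Hecke operators are compact, normal and commuting, and their
common kernel is zero.
\item[(B)] Each joint eigenfunction determines a differential operator of order
$N$ on $X$ with real monodromy. Its coefficients are the eigenvalues of the
Hamiltonians, and its single-valued solution is the Hecke eigenvalue.
\item[(C)] Every operator with real monodromy occurs exactly once on each
component of the moduli space.
\end{enumerate}

In this paper we prove (A) and (B) for all $N$ and all $X$ of genus $g\ge 2$, see
Theorem~\ref{main}. We prove (C) for $N=2$, see Theorem~\ref{complete}. For
$N\ge3$ we show that the multiplicities in (C) are finite, but we do not prove
that they equal one.

There are two geometric consequences. The operators with real monodromy form a
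discrete set, which is cut out transversally, see Theorem~\ref{transversal}. For
$N=2$ this is a theorem of Faltings \cite{Fa}. Furthermore, the norm of the
Hecke operator at a point $x\in X$, as a function of $x$, is an explicit multiple
of a power of the Poincar\'e metric, see Theorem~\ref{norm}.

For $PGL_2$-bundles on the sphere with parabolic points, (A) and (B) are proved
in \cite{EFK3}, together with (C) for four and five points. The connection of
the top eigenvalue with uniformization also appears there. Genus one with
parabolic points is studied in \cite{Kl}. In \cite{EFK2}, a differential equation
for the Hecke operators on test functions is derived from \cite{BD}, and the
description (B) is obtained assuming the analytic conjectures. To our knowledge,
for $g\ge2$ even the boundedness of the Hecke operators was not known.

Our approach has three steps. First, we observe that a product of $m$ Hecke
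operators is an orbital integral on $\mathfrak{gl}_m(\C)$. Harish-Chandra's limit
formula then writes the higher Hecke operators, the Hamiltonians and the identity
operator as determinants of derivatives of one Hecke operator, see
Proposition~\ref{local}. This gives an analog of the universal differential
operator of \cite{MTV}. Our formula for the Hamiltonians is similar to the
formula for Gaudin Hamiltonians in terms of matrix derivatives \cite{ALTZ}, see
also \cite{KP}.

Second, we integrate one of the resulting identities against the Poincar\'e
metric and obtain a sum of squares. Applied to operators, this identity gives
boundedness. Applied to eigenvalues, it shows that they tend to zero.

Third, for $N=2$ we recover an eigenfunction from its eigenvalue by a Fourier
transform. This follows Drinfeld's construction \cite{D}, whose relation to
separation of variables is explained in \cite{F}, \cite{T}. The main point is to
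show that the result descends to the moduli space. We deduce this from the
Zariski density of the spectrum.

Section~\ref{opers} concerns scalar differential operators. The Hecke operators
and the Bethe algebra are introduced in Section~\ref{hecke}. The main theorems
are proved in Sections~\ref{spectral} and~\ref{rank2}, and
Section~\ref{applications} contains applications.

\section{Differential operators with real monodromy}
\label{opers}

\subsection{Opers}
Fix $N\ge2$, a compact Riemann surface $X$ of genus $g\ge2$, and a square root
of its canonical bundle $K$. If a holomorphic line bundle $L$ has transition
functions $g_{ij}$, then $|L|^s$ denotes the smooth complex line bundle with
transition functions $|g_{ij}|^s$. Densities on a complex manifold $Y$ are
sections of $|K_Y|^2$. Throughout, each complex coordinate carries the Lebesgue
measure divided by $\pi$. The Poincar\'e metric is
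$\omega=(1-|z|^2)^{-2}|dz|^2$, where $z$ is a \emph{disc coordinate}, that is, a
coordinate given by a uniformization of $X$ by the unit disc.

Let $\cA$ be the finite-dimensional space of holomorphic differential operators
$K^{(1-N)/2}\to K^{(1+N)/2}$ of order at most $N$. It is preserved by the formal
transposition $D\mapsto D^t$. Its elements act on smooth sections of $|K|^{1-N}$
and commute with their complex conjugates. An \emph{oper} is an element of $\cA$
of the form
\[
D=\der^N+u_{N-2}\,\der^{N-2}+\dots+u_0 .
\]
Opers form an affine space over the subspace $\cT\subset\cA$ of operators of
order at most $N-2$.

The local system of solutions of an oper is irreducible. Indeed, the Wronskian
of a subsystem of rank $0<r<N$ would be a nonzero section of a flat twist of
$K^{r(r-N)/2}$, which has negative degree. We call $D$ \emph{real}, or say that
it has \emph{real monodromy}, if this local system is isomorphic to its complex
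conjugate. The solutions of $D^t$ form the dual local system. Hence $D$ is real
if and only if the system
\begin{equation}
\label{system}
D\beta=0,\qquad \overline{D^t}\beta=0
\end{equation}
has a nonzero solution among the sections of $|K|^{1-N}$. By irreducibility, such
a solution is unique up to a scalar. Locally it equals $\sum c_{ij}y_i\bar w_j$,
where $y_i$ and $w_j$ are bases of solutions of $D$ and $D^t$, and the matrix
$(c_{ij})$ is invertible. In particular, $\phi\beta\ne0$ for every nonzero
$\phi\in\cT$.

\begin{thm}
\label{transversal}
Every bounded set of opers contains only finitely many real opers. If $D$ is real
and $\phi\in\cT$ is nonzero, then $D+\varepsilon\phi$ is not real modulo
$\varepsilon^2$, where $\varepsilon$ is a real parameter.
\end{thm}

\begin{proof}
Let $\beta$ solve \eqref{system}. For $\phi\in\cT$ and any smooth section $\alpha$
of $|K|^{1-N}$, integration by parts gives
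\begin{equation}
\label{orth}
\int_X D\alpha\cdot\overline{\phi\beta}
=\int_X\alpha\cdot\overline{\phi\,\overline{D^t}\beta}=0 .
\end{equation}
If $D+\varepsilon\phi$ is real modulo $\varepsilon^2$, then
$D\alpha+\phi\beta=0$ for some $\alpha$. By \eqref{orth}, $\int|\phi\beta|^2=0$, so
$\phi=0$.

Suppose that real opers $D_n\ne D$ converge to $D$. Write
$D_n=D+\varepsilon_n\phi_n$ with $\|\phi_n\|=1$, and take solutions $\alpha_n$ of
\eqref{system} for $D_n$ of norm one. Their jets are horizontal for a convergent
sequence of connections. So along a subsequence $\phi_n\to\phi\neq0$, and
$\alpha_n$ tends to a nonzero solution $\beta$ for $D$. We have
$\int\phi_n\alpha_n\cdot\overline{\phi\beta}=0$ by \eqref{orth}. In the limit
$\phi\beta=0$, a contradiction.
\end{proof}

\subsection{Determinants}
\label{dets}
For a smooth section $\beta$ of $|K|^{1-N}$, set $\beta_0=1$ and
\[
\beta_k=\det\bigl(\der^a(-\dbar)^b\beta\bigr)_{a,b=0}^{k-1},\qquad
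G=\bigl(\der^a\dbar^b\beta\bigr)_{a,b=0}^{N-1}.
\]
Jets transform by triangular matrices, so $\beta_k$ is a section of
$|K|^{k(k-N)}$. Jacobi's determinant identity gives the Toda equations
\begin{equation}
\label{toda}
\beta_k\,\der\dbar\beta_k-\der\beta_k\,\dbar\beta_k=-\beta_{k-1}\beta_{k+1}.
\end{equation}
Let $\Delta$ be the Vandermonde determinant and $e_j$ the elementary symmetric
polynomials. Then
\begin{equation}
\label{vander}
\beta_k(x)=\frac1{k!}\,\Delta(\der)\,\Delta(-\dbar)\,
\beta(x_1)\cdots\beta(x_k)\Big|_{x_1=\dots=x_k=x}.
\end{equation}
Denote by $\tau_j$ and $\tilde\tau_j$ the right-hand side for $k=N$ with the
additional factor $e_j(\der)$ and $e_j(\dbar)$, respectively. If $\beta_N$ is
invertible, put
\[
D_\beta=\beta_N^{-1}\sum_{j=0}^N(-1)^j\tau_j\,\der^{N-j},\qquad
\tilde D_\beta=\beta_N^{-1}\sum_{j=0}^N(-1)^j\tilde\tau_j\,\dbar^{N-j}.
\]
By Cramer's rule, $D_\beta$ is the unique monic operator in $\der$ of order $N$
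that annihilates $\dbar^b\beta$ for $b<N$. In particular, it does not depend on
the coordinate. The same holds for $\tilde D_\beta$, with $\der$ and $\dbar$
interchanged.

To operators $D=\sum u_j\der^j$ and $\tilde D=\sum\tilde u_j\dbar^j$ of order at
most $N$ we attach
\[
L_a=\sum_{j>a}(-\der)^{j-1-a}\circ u_j,\qquad
\tilde L_b=\sum_{j>b}(-\dbar)^{j-1-b}\circ\tilde u_j,\qquad 0\le a,b<N.
\]

\begin{lem}
\label{inverse}
Let $\gamma=(-1)^{N-1}\beta_{N-1}/\beta_N$, and let $L_a,\tilde L_b$ be attached
to $D_\beta,\tilde D_\beta$. Then
\[
(G^{-1})_{ba}=L_a\tilde L_b\,\gamma,\qquad
D_\beta^t\gamma=0,\qquad\tilde D_\beta^t\gamma=0 .
\]
\end{lem}

\begin{proof}
Let $\Gamma=G^{-1}$, so that $\Gamma_{N-1,N-1}=\gamma$. We have $\der G=CG$, where
$C$ is the companion matrix of $D_\beta$. The equation $\der\Gamma=-\Gamma C$ reads
$\Gamma_{b,a-1}=-\der\Gamma_{ba}+u_a\Gamma_{b,N-1}$, with $\Gamma_{b,-1}=0$. Hence
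$\Gamma_{ba}=L_a\Gamma_{b,N-1}$ and $D_\beta^t\Gamma_{b,N-1}=0$. The index $b$ is
treated in the same way.
\end{proof}

All identities of this subsection are formal. They hold in the polynomial ring in
the symbols $\der^a\dbar^b\beta$, localized at $\beta_N$.

\subsection{Energy identity}
For $D=\sum u_a\der^a$, set $D^{(j)}=\sum_{a\ge j}\frac{a!}{(a-j)!}u_a\der^{a-j}$.
Then $[D,f]=\sum_{j\ge1}f^{(j)}D^{(j)}/j!$ for a holomorphic function $f$. Locally
$\omega=\sum_{n\geq1}|df_n|^2$, where $f_n=z^n/\sqrt n$ in a disc coordinate. For
$D,D'\in\cA$ and smooth sections $\alpha,\alpha'$ of $|K|^{1-N}$, consider
\[
\mathcal E(D,\alpha;D',\alpha')
=\sum_n[D,f_n]\alpha\cdot\overline{[D',f_n]\alpha'}
=\sum_{j,l=1}^N\frac{\der^{j-1}\dbar^{l-1}\omega}{j!\,l!}\,
D^{(j)}\alpha\cdot\overline{D'^{(l)}\alpha'} .
\]
The first expression does not depend on the coordinate, and the second does not
depend on the $f_n$. So $\mathcal E$ is a density on $X$. At the center of a disc
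coordinate,
\begin{equation}
\label{center}
\mathcal E(D,\alpha;D',\alpha')
=\sum_{j=1}^N\frac1j\,D^{(j)}\alpha\cdot\overline{D'^{(j)}\alpha'} .
\end{equation}

\begin{lem}
\label{parts}
Let $L_a$ and $\tilde L_b$ be attached to $D$ and $\overline{D'^t}$. Then
\[
-\int_X\Bigl(\sum_{a,b}\der^a\dbar^b\alpha\cdot L_a\tilde L_b\,\bar\alpha'\Bigr)\omega
=\int_X\mathcal E(D,\alpha;D',\alpha').
\]
\end{lem}

\begin{proof}
The expression $\sum_a\der^ay\cdot L_aw$ is the unique bidifferential operator
whose derivative is $w\,Dy-y\,D^tw$. Hence the sum on the left is a function on
$X$. Both sides are linear in $\alpha$, so we may assume that $\alpha$ is
supported in a chart. It then suffices to treat one term $|df|^2$ of $\omega$. We
have
\[
\sum_aL_a^t\circ f'\circ\der^a
=\sum_ju_j\sum_{a<j}\der^{j-1-a}\circ f'\circ\der^a=[D,f].
\]
The transpose of the analogous antiholomorphic formula is
$\sum_b(-\dbar)^b\circ\bar f'\circ\tilde L_b=-\overline{[D',f]}$. It remains to
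move the holomorphic derivatives to $\alpha$ and the antiholomorphic ones to
$\bar\alpha'$.
\end{proof}

Let $\cS$ be the set of smooth sections $\beta$ of $|K|^{1-N}$ such that
\begin{equation}
\label{S}
\beta_N=1,\qquad\beta_{N-1}=\bar\beta .
\end{equation}

\begin{prop}
\label{real}
If $\beta\in\cS$, then $D_\beta$ is a real oper, $\beta$ solves \eqref{system} for
$D_\beta$, and
\begin{equation}
\label{energy}
\int_X\mathcal E(D_\beta,\beta;D_\beta,\beta)=N\int_X\omega .
\end{equation}
Every real oper equals $D_\beta$ for exactly $N$ elements $\beta\in\cS$, which
differ by $N$-th roots of unity. In particular, $\cS$ is countable.
\end{prop}

\begin{proof}
Let $\beta_N=1$. By Lemma~\ref{inverse}, $\beta_{N-1}$ does not vanish on any open
set. So \eqref{toda} with $k=N$ gives $\beta_{N+1}=0$, that is,
$D_\beta\dbar^N\beta=0$. The operator $[\dbar,D_\beta]$ has order less than $N$ and
annihilates $\dbar^b\beta$ for $b<N$. Hence it is zero. Since
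$\tau_1=\der\beta_N=0$, the operator $D_\beta$ is an oper. Similarly,
$\tilde D_\beta$ is the conjugate of an oper.

Let also $\beta_{N-1}=c\bar\beta$ with a constant $c$. By Lemma~\ref{inverse}, the
conjugate of $(-1)^N\tilde D_\beta^t$ is monic and holomorphic, and it annihilates
$\beta$. So it equals $D_\beta$, and $\beta$ solves \eqref{system}. Integrating
$\tr(GG^{-1})=N$ and using Lemmas~\ref{inverse} and~\ref{parts}, we get
$c\int\mathcal E=N\int\omega$. Thus $c>0$. By Lemma~\ref{inverse}, $G^{-1}$ is
obtained from the matrix of derivatives of $\gamma$ by triangular operations, so
$\det G^{-1}=\det(\der^a\dbar^b\gamma)$. This says that $c^N=1$. Hence $c=1$.

Conversely, let $\beta=\sum c_{ij}y_i\bar w_j$ be a nonzero solution of
\eqref{system}. The Wronskians of the $y_i$ and of the $w_j$ are constant, so
$\beta_N$ is a nonzero constant. There are $N$ ways to rescale $\beta$ so that
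$\beta_N=1$. By Lemma~\ref{inverse}, $\bar\beta_{N-1}$ also solves \eqref{system}.
So $\beta_{N-1}=c\bar\beta$, and we have seen that $c=1$.
\end{proof}

\subsection{Estimates}
Equations \eqref{toda} for $0<k<N$ have the positive solution
\begin{equation}
\label{fuchs}
\beta^0_k=a_k\,\omega^{k(k-N)/2},\qquad
a_k=\prod_{j=0}^{k-1}\frac{j!}{(N-1-j)!},\qquad\beta_0^0=\beta_N^0=1 .
\end{equation}

\begin{prop}
\label{decay}
Let $\beta\in\cS$ and $0<k<N$.
\begin{enumerate}
\item[(i)] We have $|\beta_k|\le\beta_k^0$. If $\beta_1,\dots,\beta_{N-1}$ are
positive everywhere, then $\beta_k=\beta_k^0$.
\item[(ii)] The section $\beta_k$ tends to zero uniformly on $X$ as $\beta$ leaves
the finite subsets of $\cS$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m_k=\max|\beta_k|/\beta_k^0$. At a point of maximum,
$\der\dbar\log|\beta_k|\le\der\dbar\log\beta_k^0$. By \eqref{toda}, this implies
$m_k^2\le m_{k-1}m_{k+1}$. Since $m_0=m_N=1$, we get $m_k\le1$. For a positive
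solution, the same argument with minima gives the opposite inequality. This
proves (i).

Consider a sequence of distinct elements $\beta\in\cS$. By
Theorem~\ref{transversal}, $D=D_\beta$ tends to infinity. Fix a small chart. By
\eqref{energy} and \eqref{center}, the functions $D^{(j)}\beta$, $0\le j\le N$,
are bounded in $L^2$. Since $D^{(N)}=N!$ and $D^{(N-1)}=N!\,\der$, we may assume
that $\beta$ converges in $L^2_{loc}$ to some $\beta_\infty$. The coefficients
$u_a$ of $D$ lie in fixed finite-dimensional spaces of holomorphic functions.
After passing to a subsequence, there is an index $a$ such that
$\|u_a\|\to\infty$, the $u_j$ with $j>a$ are bounded, and $u_a/\|u_a\|\to u\ne0$.
Dividing $D^{(a)}\beta$ by $\|u_a\|$ and taking the limit in distributions, we
get $u\beta_\infty=0$. Therefore $\beta\to0$ in $L^2(X)$.

By \eqref{toda} and (i),
\[
\der\dbar|\beta|^4=4\bigl|\der|\beta|^2\bigr|^2
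-4\operatorname{Re}(\bar\beta^2\beta_2)\ge-C .
\]
So $|\beta(x)|^4$ exceeds its mean over a disc of radius $r$ by at most $Cr^2$.
Hence $m_1\to0$. Finally, $m_k^2\le m_{k-1}$ gives $m_k\to0$ for all $k<N$.
\end{proof}

\section{Hecke operators and Bethe algebra}
\label{hecke}

\subsection{Hecke operators}
Let $M=\bigsqcup_{d\in\Z/N}M_d$ be the orbifold of stable bundles of rank $N$ on
$X$, taken up to tensoring with line bundles. Here $d$ is the degree. For any
bundle $E$, set
\[
\cK_E=\det R\Gamma(\End E)=\det H^0(\End E)\otimes\det H^1(\End E)^{-1}.
\]
Up to a constant line, $\cK$ restricts to the canonical bundle of $M$. Let $\cH$
be the Hilbert space of square integrable sections of $|\cK|$ on $M$. We extend
such sections by zero to bundles that are not stable.

Let $x\in X$ and $E(-x)\subset E'\subset E$ with $\dim E/E'=k$. Put
$I=\End E\cap\End E'$. Then $T=\End E/I$ is the tangent space to the Grassmannian
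of all such $E'$ for fixed $E$, and $T'=\End E'/I$ plays the same role for fixed
$E'$. The polar part of the trace of a product is a perfect pairing
$T\otimes T'\to K_x^{-1}$. Hence
\begin{equation}
\label{iso}
\cK_{E'}=\cK_E\otimes\det T'\otimes(\det T)^{-1}
=\cK_E\otimes(\det T)^{-2}\otimes K_x^{k(k-N)} .
\end{equation}
Following \cite{EFK2}, we define the \emph{Hecke operators} by integration over
the Grassmannian,
\[
(H_{k,x}\psi)(E)=\int_{E'}\psi(E')\ \in\ |\cK_E|\otimes|K_x|^{k(k-N)},
\qquad H_x=H_{1,x}.
\]
On $M$, the operator $H_{N,x}$ is the identity. The space of pairs $(E',E)$ has
canonical bundle $\det R\Gamma(I)$, and both of its projections are submersions.
Since \eqref{iso} is symmetric in $E$ and $E'$, we have
\begin{equation}
\label{adjoint}
\langle H_{k,x}\psi,f\rangle=\langle\psi,H_{N-k,x}f\rangle
\end{equation}
whenever the integrals converge absolutely. Modifications at different points
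commute, and so do the corresponding operators. The duality $E\mapsto E^*$
interchanges $H_{k,x}$ and $H_{N-k,x}$.

\subsection{Orbital integrals}
For $h\in C_c^\infty(\mathfrak{gl}_m(\C))$, define a symmetric function $O_h$ on
$\C^m$ by requiring that
\begin{equation}
\label{orbital}
\int\rho(\spec A)\,h(A)\,dA
=\frac1{m!}\int\rho(\bx)\,|\Delta(\bx)|^2\,O_h(\bx)\,d\bx
\end{equation}
for all symmetric functions $\rho$. We also regard $e_j$ as an invariant
polynomial on $\mathfrak{gl}_m$. The next lemma is Harish-Chandra's limit formula
\cite{HC}. We include a proof to fix the constant.

\begin{lem}
\label{limit}
The function $O_h$ is smooth and depends continuously on $h$. Moreover,
\[
\frac1{m!}\bigl(e_j(\der)\Delta(\der)\Delta(-\dbar)\,O_h\bigr)(x,\dots,x)
=\bigl(e_j(\der_A)h\bigr)(x\cdot1),
\]
and the same holds with $e_j(\dbar)$ in place of $e_j(\der)$.
\end{lem}

\begin{proof}
By the Schur decomposition,
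$O_h(\bx)=C\int_{U(m)}\int_{\mathfrak n}h(k(\bx+n)k^{-1})\,dn\,dk$, where
$\mathfrak n$ is the space of strictly upper triangular matrices. Consider the
Fourier transform with kernel $\exp(\tr AB-\overline{\tr AB})$, for which our
measures are self-dual. Since $\mathfrak n$ is the annihilator of the upper
triangular matrices, $\widehat{O_h}=O_{\hat h}$. Now write the right-hand side of
the lemma by Fourier inversion and apply \eqref{orbital} to $\hat h$.
\end{proof}

\subsection{Products of Hecke operators}
Let $Q_m(E)$ be the smooth projective variety of subsheaves of colength $m$ in
$E$. Fix a bundle $E_0$, and let $\cF$ be the space of smooth sections of $|\cK|$
on $\bigsqcup_mQ_m(E_0)$. The operators $H_{k,x}$ act on $\cF$ and depend smoothly
on $x$. They commute at distinct points, hence at all points, and so do their
derivatives. Therefore, for any differential polynomial $P$ in $\beta$ we may
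substitute $H$ for $\beta$ and get an operator $P[H]$ on $\cF$.

Let $U\subset X$ be a finite union of disjoint discs, embedded in $\C$ by a
coordinate $z$. Trivialize $E$ over $U$. An $N\times N$ matrix $A$ close to
$x\cdot1$, $x\in U$, defines a point $(z-A)E$ of $Q_N(E)$.

\begin{prop}
\label{local}
On the part of $Q_m(E)$ where $E/E'$ is supported in $U$, there is a holomorphic
isomorphism $\cK_{E'}\simeq\cK_E\otimes K_{Q_m(E)}^2$ with the following
properties. Let $F\in\cF$, regarded as a density by means of this isomorphism.
\begin{enumerate}
\item[(i)] For a symmetric function $\rho$ with compact support in $U^m$,
\[
\int_{Q_m(E)}\rho(\supp E/E')\,F(E')
=\frac1{m!}\int\rho(\bx)\,|\Delta(\bx)|^2\,(H_{x_1}\cdots H_{x_m}F)(E)\,d\bx .
\]
\item[(ii)] For $k\le N$, we have $\beta_k[H](x)=H_{k,x}$.
\item[(iii)] Writing $F$ in the coordinates $A$, we have
$\bigl(\tau_j[H](x)F\bigr)(E)=e_j(\der_A)\,F\bigl((z-A)E\bigr)\big|_{A=x\cdot1}$,
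and similarly for $\tilde\tau_j$ and $\dbar_A$.
\end{enumerate}
\end{prop}

\begin{proof}
The line $\delta=\cK_{E'}\otimes\cK_E^{-1}$ is the relative determinant of the
sheaves $\End E'$ and $\End E$. It depends only on their restrictions to $U$. So
we may replace $E$ by $\cO^N$ on the affine line, where everything is defined over
$\Z$. Then $Q_m=Y/GL_m$, where $Y$ is the set of pairs $A\in\mathfrak{gl}_m$,
$B:\C^N\to\C^m$ such that the image of $B$ generates $\C^m$ under $A$.

Let $\tilde Q$ be the variety of chains of $m$ modifications of length one. It is
a tower of projective bundles over the affine space with coordinates $\bx$. The
map $\tilde Q\to Q_m$ forgets an $A$-invariant flag, so its Jacobian is
$\Delta(\bx)$. Dividing by $\Delta$, we identify the pullback of $K_{Q_m}$ with
$K_{\tilde Q}$. By \eqref{iso}, the pullback of $\delta$ is $K_{\tilde Q}^2$.
Since $Y$ is open in a vector space, every line bundle on $Q_m$ is a power of
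$\det(E/E')$, and a nonzero power stays nontrivial on $\tilde Q$. Hence
$\delta\simeq K_{Q_m}^2$ over $\Z$. The only units on $\tilde Q$ over $\Z$ are
$\pm1$, so this isomorphism agrees up to sign with the composition of the
isomorphisms \eqref{iso}. This proves (i).

After multiplying $F$ by a cutoff function of $\supp E/E'$, we can lift it to a
smooth density with compact support on $Y$. Let $h(A)\,dA$ be the image of the
lift on $\mathfrak{gl}_m$. By (i), $(H_{x_1}\cdots H_{x_m}F)(E)=O_h(\bx)$. The
locus $A=x\cdot1$ in $Q_m$ is the Grassmannian defining $H_{m,x}$. Division by
$dA$ identifies the restriction of $K_{Q_m}$ with the canonical bundle of this
Grassmannian, and $h(x\cdot 1)$ is the resulting integral of $F$. This
identification is defined over $\Z$, so it again agrees with \eqref{iso} up to
sign. Thus $h(x\cdot1)=(H_{m,x}F)(E)$, and Lemma~\ref{limit} gives (ii).

Let $m=N$. Near $A=x\cdot1$ the matrix $B$ is invertible. We can set $B=1$ and use
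$A$ as a coordinate. If $F$ is supported in this chart, we can take $h=F$. If $F$
vanishes near $E(-x)$, we can take $h$ vanishing near $x\cdot1$. Now (iii) follows
from Lemma~\ref{limit}.
\end{proof}

\subsection{Universal differential operator}
\label{universal}
For a smooth half-density $\psi$ on $M$, set
\[
\bigl(B_j(x)\psi\bigr)(E)=e_j(\der_A)\,\psi\bigl((z-A)E\bigr)\big|_{A=x\cdot1},
\qquad \cD=\sum_{j=0}^N(-1)^jB_j(x)\,\der^{N-j}.
\]
Define $\tilde B_j(x)$ and $\tilde\cD$ by complex conjugation. Since $E(-x)$ and
$E$ are the same point of $M$, $B_j(x)$ is a holomorphic differential operator on
$M$. It depends holomorphically on $x$, and $B_0=1$, $B_1=0$. We call $\cD$ the
\emph{universal differential operator}, and the algebra generated by the $B_j(x)$
the \emph{Bethe algebra}.

A cotangent vector to $M$ is a traceless Higgs field
$\Phi\in H^0(\End E\otimes K)$. The derivative of $(z-A)E$ at $A=x\cdot1$ in the
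direction $\dot A$ is the class of $\pm\dot A/(z-x)$ in $H^1(\End E)$. Hence the
symbol of $B_j(x)$ is $\pm e_j(\Phi(x))$. So the $B_j(x)$ are quantum Hitchin
Hamiltonians.

A stable bundle is \emph{very stable} if it has no nonzero nilpotent Higgs field.
Such bundles form a Zariski open dense subset of $M$ by \cite{Lau}. Over this
subset, the symbols of the $B_j(x)$ have no common zero other than $\Phi=0$.

Let $M^\circ\subset M$ be the open set of bundles $E$ such that every
$E^+\supset E$ with $\dim E^+/E=1$ is stable.

\begin{lem}
\label{generic}
The set $M^\circ$ is dense in $M_d$ unless $g=2$ and $d=-1$. If
$\psi\in C_c^\infty(M^\circ)$, then $\psi$ is smooth on any family of bundles near
a subsheaf of colength one of a stable bundle. Moreover, $H_x\psi$ is smooth with
compact support on $X\times M$.
\end{lem}

\begin{proof}
For a generic $E$, every subbundle $F$ of rank $0<r<N$ satisfies
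\begin{equation}
\label{segre}
r\deg E-N\deg F\ge r(N-r)(g-1),
\end{equation}
see \cite{Lan}. For $E^+$, the left-hand side is then at least
$(N-r)(r(g-1)-1)$. It can vanish only if $g=2$, $r=1$, and $N$ divides
$\deg E^+$. This proves the first claim.

Consider the Hausdorff space of pairs $E'\subset E$ of colength one with $E$
stable. The pairs with $E'\in\supp\psi$ form a compact subset of it. Hence
$\psi(E')$ is smooth with compact support on this space. Every deformation of $E'$
extends locally to a deformation of the pair. The other claims follow.
\end{proof}

\begin{lem}
\label{transfer}
Consider a formal identity of Section~\ref{dets}, written as a polynomial in
$\beta$, $\beta_{N-1}$, $\beta_N^{\pm1}$, $\tau_j$, $\tilde\tau_j$ and their
derivatives. Replace these by $H_1$, $H_{N-1}$, $1$, $B_j$, $\tilde B_j$, and apply
the result to a smooth half-density $\psi$ at a point $E_0\in M$. The identity
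remains true, with the operators $B_j,\tilde B_j$ in any positions, in the
following cases:
\begin{enumerate}
\item[(a)] $H_1$ and $H_{N-1}$ do not occur;
\item[(b)] each term has one Hecke factor $H_1$, and $\psi\in C_c^\infty(M^\circ)$;
\item[(c)] each term has one Hecke factor $H_{N-1}$, and $E_0\in M^\circ$;
\item[(d)] each term has two Hecke factors $H_{N-1}$, $H_1$, in this order,
$\psi\in C_c^\infty(M^\circ)$, and $E_0\in M^\circ$.
\end{enumerate}
\end{lem}

\begin{proof}
After multiplication by a power of $\beta_N$, the identity holds on $\cF$. By
Proposition~\ref{local}, the value of each term at $(x,E_0)$ depends only on the
germ of $F\in\cF$ along the compact set of bundles reached from $E_0$ by the
corresponding modifications at $x$. In each of the four cases $\psi$ is smooth
near these sets, by Lemma~\ref{generic} and the definition of $M^\circ$. Choose
$F\in\cF$ equal to $\psi$ near them. On such germs $\beta_N[H]$ acts as the
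identity, and $\tau_j[H]$, $\tilde\tau_j[H]$ act as $B_j$, $\tilde B_j$.
\end{proof}

By case (a), $\cD$ has the same transformation law as $D_\beta$ under a change of
coordinate. So $\cD=\sum_i\mathbf B_i\,\phi_i$, where the $\phi_i$ form a basis of
$\cA$ and the $\mathbf B_i$ lie in the Bethe algebra.

\section{Spectral decomposition}
\label{spectral}

\subsection{Boundedness in the mean}
For a continuous section $\rho$ of $|K|^{N+1}$, put $H(\rho)=\int_X\rho(x)H_x$.

\begin{prop}
\label{bounded}
For every $\psi\in\cH$, the integral $H(\rho)\psi$ converges absolutely almost
everywhere. The operators $H(\rho)$ are bounded and normal, and they commute.
\end{prop}

\begin{proof}
Let $\psi\in C_c^\infty(M^\circ)$. We first show that on $M^\circ$
\begin{equation}
\label{sa}
(-1)^N\tilde\cD^t=\sum_i\mathbf B_i^*\,\bar\phi_i ,
\end{equation}
where $*$ is the formal adjoint on $M$. Write the difference of the two sides as
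$\sum_{a<N}C_a^*\dbar^a$. The $C_a$ are differential operators on $M$ that depend
holomorphically on $x$.

Apply Lemma~\ref{transfer}(c) to the identity $\tilde D_\beta^t\gamma=0$, and take
adjoints using \eqref{adjoint}. Apply Lemma~\ref{transfer}(b) to the identity
$D_\beta\beta=0$. Subtracting, we get $\sum_a(\der^aH)\,C_a\psi=0$. Hence
$\sum_a(\der^a\dbar^bH)\,C_a\psi=0$ for all $b$. By Lemmas~\ref{inverse}
and~\ref{transfer}(d), the matrix of operators $(\der^a\dbar^bH)$ has a left
inverse on test functions on $M^\circ$. So $C_a\psi=0$, which proves \eqref{sa}.

Now apply Lemma~\ref{transfer}(d) to the identity
$\sum_{a,b}L_a\tilde L_b\gamma\cdot\der^a\dbar^b\beta=N$. Place the coefficients
of $\tilde\cD$ on the left and those of $\cD$ on the right. Take the scalar
product with $\psi$, multiply by $\omega$, and integrate over $X$. By
\eqref{adjoint}, \eqref{sa} and Lemma~\ref{parts},
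\[
N\|\psi\|^2\int_X\omega=\int_M\int_X\sum_{i,j}
\mathcal E\bigl(\phi_i,H\mathbf B_i\psi;\ \phi_j,H\mathbf B_j\psi\bigr).
\]
By \eqref{center}, the integrand is a sum of $N$ squares. Since $B_0=1$, the last
of them is $N^{-1}|N!\,H_x\psi|^2$. Therefore,
\[
\int_X\|H_x\psi\|^2\,\omega^N\le\frac{\|\psi\|^2}{(N-1)!^2}\int_X\omega .
\]
The kernel of $H_x$ is positive. By Fatou's lemma, the inequality extends to all
square integrable $\psi$ on $M^\circ$, with absolutely convergent integrals.

This proves boundedness on every component, except for $M_{-1}$ when $g=2$. The
operator $H(\rho):L^2(M_{-1})\to L^2(M_0)$ is adjoint to an average of the
operators $H_{N-1,x}$ on $L^2(M_0)$. That average is bounded by the duality
$E\mapsto E^*$. Commutativity and normality follow from \eqref{adjoint} and
Fubini's theorem.
\end{proof}

\subsection{Smoothness of matrix coefficients}
\begin{lem}
\label{smooth}
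Let $\psi\in\cH$ and $f\in C_c^\infty(M)$. The function
$\langle H_{x_1}\cdots H_{x_m}\psi,f\rangle$ coincides almost everywhere with a
smooth function on $X^m$, whose derivatives are bounded by constants times
$\|\psi\|$. Substituting this function for $\beta(x_1)\cdots\beta(x_m)$ in the
definitions of $\beta_k$, $\tau_j$, $\tilde\tau_j$, we obtain
\[
\langle H_{k,x}\psi,f\rangle,\qquad\langle B_j(x)\psi,f\rangle,\qquad
\langle\tilde B_j(x)\psi,f\rangle .
\]
The first integral converges absolutely for every $x$. The other two are
understood in the sense of distributions.
\end{lem}

\begin{proof}
Let $Z$ be the space of pairs $E'\subset E$ of colength $m$, where $E$ is stable
and $E/E'$ is supported in $U$. By Proposition~\ref{local},
$\Theta=\psi(E')\overline{f(E)}$ is a density on $Z$. We multiply it by a cutoff
function of $\supp E/E'$, so that it has compact support. Part (i) of that
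proposition is an identity of measures, so it applies to $\Theta$. Together with
Proposition~\ref{bounded}, it gives $\int_Z|\Theta|\le C\|\psi\|$.

Near a given pair, choose a versal family $E'_u$, trivialized over $U$. The
bundles $E\supset E'_u$ are dual to subsheaves of $(E'_u)^*$, so they are
described by pairs $(A,B)$ as before. The map from the space of triples $(u,A,B)$
to $Z$ is a submersion. Taking $f$ positive near $E$, we conclude that
\begin{equation}
\label{L1}
\int|\psi(E_u')|\,du\le C\|\psi\|
\end{equation}
on a neighborhood of the given value of $u$.

Cover the support of $\Theta$ by finitely many such submersions. Choose smooth
nonnegative densities with compact support along their fibers, of total mass one
over this support. They lift $\Theta$ to a sum of densities
$\psi(E'_u)\,\chi(u,A,B)$, where each $\chi$ is smooth with compact support and
does not depend on $\psi$. By \eqref{L1}, the function
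\[
h(A)=\sum\int\psi(E'_u)\,\chi(u,A,B)\,du\,dB
\]
is smooth, and its derivatives are bounded by constants times $\|\psi\|$. Our
function equals $O_h$, which proves the first claim.

It remains to apply Lemma~\ref{limit}. The value $h(x\cdot1)$ is an absolutely
convergent integral of $\Theta$ over the locus $A=x\cdot1$, with respect to a
measure that does not depend on $\Theta$. For smooth densities $\Theta$ it is the
Hecke integral, by Proposition~\ref{local}(ii). So it is the Hecke integral in
general.

For $m=N$, split $\Theta$ by a partition of unity. The part supported away from
the locus $E'=E(-x)$ does not contribute to $h$ near $x\cdot1$. Near that locus
$E'$ is stable. There the formulas for $B_j$ and $\tilde B_j$ hold for smooth
$\psi$ by Proposition~\ref{local}(iii), and for all $\psi$ by continuity.
\end{proof}

\subsection{Main theorem}
\begin{thm}
\label{main}
Let $N\ge2$ and $g\ge2$.
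\begin{enumerate}
\item[(i)] For every $x\in X$ and $0<k<N$, the integral $H_{k,x}$ defines a compact
operator on $\cH$. These operators commute, and $H_{k,x}^*=H_{N-k,x}$.
\item[(ii)] The space $\cH$ is a Hilbert direct sum
$\bigoplus_{\beta\in\cS}\cH_\beta$ of finite-dimensional subspaces, and $H_{k,x}$
acts on $\cH_\beta$ by the scalar $\beta_k(x)$. In particular, the common kernel
of the operators $H_x$ is zero.
\item[(iii)] The elements of $\cH_\beta$ are eigendistributions of the Bethe algebra
and of its complex conjugate. The eigenvalue of $\cD$ is the real oper $D_\beta$.
These elements are real analytic on the very stable locus.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition~\ref{bounded} and the spectral theorem, we can identify $\cH$ with
a space $L^2(\Sigma)$ on which each $H(\rho)$ is the multiplication by a function
$m_\rho(s)$.

Let $f\in C_c^\infty(M)$. By Lemma~\ref{smooth}, there is a smooth $\cH$-valued
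function $f_{\bx}$ on $X^m$ with
$\langle H_{x_1}\cdots H_{x_m}\psi,f\rangle=\langle\psi,f_{\bx}\rangle$. By
Fubini's theorem and the Sobolev embedding, $f_{\bx}(s)$ is smooth in $\bx$ for
almost all $s$, and the derivatives of $f_{\bx}$ can be computed pointwise in $s$.
Take $m=1$, and let $f$ and $\rho$ run over countable dense sets. We see that for
almost every $s$ there is a smooth section $\beta^s$ of $|K|^{1-N}$ with
$m_\rho(s)=\int\rho\,\beta^s$. Integrating against products
$\rho_1(x_1)\cdots\rho_m(x_m)$, we get
\[
f_{\bx}(s)=\overline{\beta^s(x_1)\cdots\beta^s(x_m)}\,f(s).
\]
Now Lemma~\ref{smooth} gives
\begin{equation}
\label{eigen}
\langle H_{k,x}\psi,f\rangle=\int_\Sigma\beta^s_k(x)\,\psi\bar f,\qquad
\langle B_j(x)\psi,f\rangle=\int_\Sigma\tau_j[\beta^s](x)\,\psi\bar f,
\end{equation}
and a similar formula for $\tilde B_j$.

Since $H_{N,x}=1$, we have $\beta_N^s=1$. By \eqref{adjoint}, we have
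$\beta_{N-1}^s=\overline{\beta^s}$. So $\beta^s\in\cS$ for almost all $s$. The set
$\cS$ is countable by Proposition~\ref{real}. Therefore $\cH$ is the direct sum of
the subspaces $\cH_\beta=L^2(\{s:\beta^s=\beta\})$. By \eqref{eigen} and
Proposition~\ref{decay}(i), the operators $H_{k,x}$ are bounded, and all
eigenvalues are as stated.

Let $\psi\in\cH_\beta$. Near a very stable bundle, the symbols of the $B_j(x)$
generate an ideal that contains all homogeneous polynomials of large degree. So
the eigenvalue equations express all sufficiently high holomorphic derivatives of
$\psi$ through lower ones. The same holds for antiholomorphic derivatives. Thus a
finite jet of $\psi$ is horizontal for a real analytic connection. Hence $\psi$ is
real analytic on the very stable locus, and it is determined by a finite jet at
one point of each $M_d$. So $\dim\cH_\beta<\infty$. Compactness now follows from
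Proposition~\ref{decay}(ii).
\end{proof}

\begin{rem}
If $\zeta^N=1$, then multiplication by $\zeta^{-d}$ on $M_d$ maps $\cH_\beta$ onto
$\cH_{\zeta\beta}$. Hence the multiplicity of the oper $D_\beta$ in each space
$L^2(M_d)$ equals $\dim\cH_\beta$.
\end{rem}

\section{Completeness for $N=2$}
\label{rank2}

In this section $N=2$. Then $\cT=H^0(K^2)$, and $\cS$ consists of the real
sections of $|K|^{-1}$ with $|\der\beta|^2-\beta\,\der\dbar\beta=1$.

\begin{thm}
\label{complete}
We have $\dim\cH_\beta=1$ for every $\beta\in\cS$. Thus each of the spaces
$L^2(M_0)$, $L^2(M_1)$ has an orthonormal basis of eigenfunctions of the Bethe
algebra, labelled bijectively by the real opers of order two.
\end{thm}

\noindent The theorem is proved in Section~\ref{proof2}.

\subsection{Fourier transform}
Let $n=g-1$ or $n=g$. For $\cN\in\Pic^n$, let $V=H^1(\cN^{-1})$, so that
$\dim V=n+g-1$ and $V^*=H^0(K\cN)$. A vector $e\in V$ defines an extension
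$0\to\cO\to E_e\to\cN\to0$. Let $P_n\to\Pic^n$ be the bundle with fibers
$\mathbb P(V)$, and let $\pi_n$ send $(\cN,e)$ to $E_e$. The dual projective bundle
$S_n$ is the symmetric power of $X$ of degree $n+2g-2$.

Up to a constant line, $\cK_{E_e}=\det R\Gamma(\cN)\otimes(\det V)^{-1}$. So a
section $\Psi$ of $\pi_n^*|\cK|$ is a family of half-densities on the spaces $V$,
with values in $|\det R\Gamma(\cN)|$. It satisfies $\Psi(te)=|t|^{-2n}\Psi(e)$. Let
$\hat\Psi$ be its Fourier transform, restricted to $V^*\setminus0$. If
$\sigma\in V^*$ has divisor $\by=\sum y_i$, then $\hat\Psi(\sigma)$ lies in
\[
|\det R\Gamma(\cN)|\otimes|\det R\Gamma(K\cN)|^{-1}
\simeq|\det(\cN|_{\by})|\otimes|\det(K\cN|_{\by})|^{-1}
=\bigotimes_i|K_{y_i}|^{-1}.
\]
Thus $\hat\Psi$ is a section on $S_n$ of the same line bundle as the product
$\beta(\by)=\prod_i\beta(y_i)$.

On spherical harmonics of degree $2j$, the transform acts by a constant times
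$(-1)^j\,\Gamma(j+g-1)/\Gamma(j+n)$, see \cite[Ch.~III, \S3.3]{St}. So it is
bijective on distributions. Along the fibers, it identifies $L^2$ with the Sobolev
space of order $n-g+1$.

Let $\cN\in\Pic^{g-1}$ and $x\in X$. The map $H^1(\cN(x)^{-1})\to H^1(\cN^{-1})$ is
onto, and its kernel is a line $\ell_x$. For a section $\Psi$ on $P_g$, let
$R\Psi(e,x)$ be its integral over the fiber of this map above $e$. This affine
line parametrizes all bundles containing $E_e$ with colength one at $x$, except
one. The Hecke density on it is the modulus of an invertible algebraic function on
$H^1(\cN(x)^{-1})$ times the Lebesgue measure. So it is a Lebesgue measure that
depends only on $(\cN,x)$. We use this measure to define $R$. Then
\begin{equation}
\label{RH}
R\,\pi_g^*\psi=\pi_{g-1}^*H_x\psi .
\end{equation}

\begin{lem}
\label{slice}
Suppose that $R|\Psi|$ is locally integrable over an open set
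$\Omega\subset\Pic^{g-1}\times X$. Then $\Psi$ is locally integrable over the image
of $\Omega$ in $\Pic^g$. Over $\Omega$, on the set $x\notin\by$, we have an equality
of distributions
\[
\widehat{R\Psi}(\by,x)=C\,\hat\Psi(\by+x),
\]
where $C>0$ is a constant. If $\Psi\in L^2(P_g)$, the assumption holds for every
$\Omega$.
\end{lem}

\begin{proof}
For smooth $\Psi$, the formula says that the Fourier transform turns integration
along a line into restriction to a hyperplane. The factor $C$ is the modulus of a
holomorphic automorphism of a line bundle on the compact variety
$S_{g-1}\times X$. So it is constant.

In polar coordinates one sees that the integral of $R|\Psi|$ over a fiber of
$P_{g-1}$ is comparable with $\int|\Psi|\,r_x^{2-2g}$. The latter integral is taken
over the fiber of $P_g$, and $r_x$ is the distance to the point $\ell_x$. The
weight $r_x^{2-2g}$ is bounded below. This gives the first claim. The formula
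follows by approximating $\Psi$ by smooth sections in the weighted $L^1$ norm.

The fiber of $P_g$ has real dimension $4g-4$. Hence
$\int(r_xr_{x'})^{2-2g}\le C'(1+|\log\dist(\ell_x,\ell_{x'})|)$. The map
$x\mapsto\ell_x$ is holomorphic and nonconstant, so the right-hand side is
integrable in $x,x'$, uniformly on $\Pic^g$. Thus $\int_Xr_x^{2-2g}$ lies in
$L^2(P_g)$, which proves the last claim.
\end{proof}

The map $\pi_n$ is a submersion to the moduli stack where $H^1(\cN)=0$, and its
relative tangent space is $H^0(\cN)$. Let $\Pic^\circ\subset\Pic^g$ be the locus
where $H^1(\cN)=0$. Its complement has codimension two.

\begin{lem}
\label{whittaker}
Let $\psi\in\cH_\beta$ be nonzero. Then $\pi_g^*\psi$ is locally integrable over
$\Pic^\circ$. On a Zariski open subset of $S_g$, its Fourier transform equals
$c\,\beta(\by)$ with $c\ne0$. In particular, $\dim\cH_\beta\le1$.
\end{lem}

\begin{proof}
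Where $H^0(\cN)=0$, the map $\pi_{g-1}$ is \'etale of bounded degree, so it pulls
back $\cH$ to $L^2_{loc}$. By \eqref{RH}, Lemma~\ref{slice} applies to
$\Psi=\pi_g^*\psi$ and $\Omega=\{H^0(\cN)=0\}\times X$. The image of $\Omega$ is
$\Pic^\circ$. We get
\[
C\,\hat\Psi(\by+x)=\beta(x)\,w(\by),
\]
where $w\in L^2_{loc}$ is the Fourier transform of $\pi_{g-1}^*\psi$. So on a
Zariski open set, $\hat\Psi(\by+x)/\beta(\by+x)$ is a symmetric function that does
not depend on one of its variables. Hence it is a constant $c$.

If $c=0$, then $\psi$ vanishes on $M_{g-1}$. Since $H_x\psi=\beta(x)\psi$, it
vanishes on the other component too.
\end{proof}

\subsection{Descent}
Locally on $\Pic^\circ$, choose a generator $\xi$ of the line $H^0(\cN)$.
Differentiation along the fibers of $\pi_g$ in the direction $\xi$ is a first order
holomorphic operator $v$ on sections of $\pi_g^*|\cK|$. The automorphisms of $\cN$
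act on $\xi$ and $e$ with opposite weights, so $v$ raises the degree in $e$ by one.
Therefore
\[
v=\sum_ia_i\,\der_{u_i}+\sum_jb_j\,\der_{e_j}+c ,
\]
where $u_i$ are coordinates on $\Pic^\circ$, the coefficients $a_i$, $c$ are linear
in $e$, and the $b_j$ are quadratic in $e$. The Fourier transform turns $v$ into a
holomorphic differential operator $\hat v$ on $S_g$ of order at most two.

\begin{lem}
\label{descent}
For every $\beta\in\cS$, there is a real section $\Psi\in L^2(P_g)$ such that
$\hat\Psi=\beta(\by)$ and $v\Psi=0$.
\end{lem}

\begin{proof}
We first show that the opers $D_{\beta'}$ with $\cH_{\beta'}\ne0$ are Zariski dense
among all opers. Let a polynomial $p$ vanish at them. By Theorem~\ref{main}, the
differential operator obtained by evaluating $p$ at $\cD$ annihilates all test
functions. For a very stable bundle, the map $\Phi\mapsto\det\Phi$ to $H^0(K^2)$
is a finite map between spaces of equal dimension, so it is onto. Considering the
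symbol, we get $p=0$.

Next, consider $\hat v$ where the points $y_i$ are distinct. Given an oper
$D=\der^2+u_0$, reduce $\hat v$ modulo the left ideal generated by the operators
$\der_{y_i}^2+u_0(y_i)$. The result has the form
$\sum_Ic_I(\by,D)\prod_{i\in I}\der_{y_i}$, where the $c_I$ are polynomial in $D$.
Since the matrix $G$ is invertible, $\hat v\,\beta'(\by)=0$ if and only if all
$c_I(\by,D_{\beta'})$ vanish.

If $\psi\in\cH_{\beta'}$ is nonzero, then $\pi_g^*\psi$ is locally integrable and
constant along the fibers. So $v\,\pi_g^*\psi=0$, and $\hat v\,\beta'(\by)=0$ by
Lemma~\ref{whittaker}. By Zariski density, the $c_I$ vanish identically. Hence
$\hat v\,\beta(\by)=0$ outside the discriminant for every $\beta\in\cS$.

The section $\beta(\by)$ is bounded. In smooth coordinates on $S_g$, its gradient
is $O(|\Delta(\by)|^{-1})$, while the volume form is $|\Delta(\by)|^2d\by$. A
complex hypersurface has capacity zero, so $\beta(\by)$ lies in the Sobolev space
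$W^{1,2}(S_g)$. Thus $\Psi\in L^2(P_g)$. Moreover, $\hat v\,\beta(\by)$ lies in
$W^{-1,2}_{loc}$ and is supported on a set of capacity zero. So it vanishes.
Finally, $\Psi$ is real because $\hat\Psi$ is real and even.
\end{proof}

\begin{lem}
\label{fibers}
Over a Zariski open subset of $M_g$, the map $\pi_g$ is a proper submersion. Its
fibers are connected curves, whose maps to $\Pic^g$ are nonconstant.
\end{lem}

\begin{proof}
The fiber over $E$ is the set of line subbundles $L\subset E$ with
$\deg E-2\deg L=g$. For generic $E$, every subsheaf of rank one and of this degree
is a subbundle, by \eqref{segre}. So the fiber is compact. It is smooth by generic
smoothness.

Take a reduced divisor $Z$ of large degree. The spaces
$\mathbb PH^0(E\otimes L^{-1}(Z))$ form a projective bundle over the Picard
variety, of total dimension $2\deg Z+1$. The underlying vector bundle is an
extension of two Picard bundles. These have ample duals \cite{FL}, so $\cO(1)$ is
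ample. Our fiber is defined by the vanishing at $Z$, that is, by $2\deg Z$ sections
of line bundles numerically equivalent to $\cO(1)$. Such an intersection of ample
divisors is nonempty and connected.

The derivative of $\cN$ along the fiber is $\pm2\xi e\in H^1(\cO)$. It is nonzero
for generic $e$, since multiplication by $\xi$ maps $H^1(\cN^{-1})$ onto
$H^1(\cO)$.
\end{proof}

\subsection{Proof of Theorem~\ref{complete}}
\label{proof2}
By Lemma~\ref{whittaker}, it remains to show that $\cH_\beta\ne0$. Take $\Psi$ from
Lemma~\ref{descent}. It is annihilated by $v$ and by $\bar v$. By
Lemma~\ref{fibers}, $\Psi=\pi_g^*\psi$ for a nonzero measurable half-density $\psi$
on $M_g$.

Let $\eta_1,\dots,\eta_g$ be a basis of holomorphic one-forms on $\Pic^g$. The
exterior product with $\eta_i$ is a holomorphic map $\pi_g^*\cK\to K_{P_g}$ over
$\Pic^\circ$. It extends to $P_g$ by Hartogs' theorem. Hence
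\[
\int_{M_g}|\psi(E)|^2\sum_i\int_{\pi_g^{-1}(E)}|\eta_i|^2\le C\|\Psi\|^2 .
\]
By Lemma~\ref{fibers}, the inner sum is a positive constant for generic $E$. So
$\psi\in\cH$.

By \eqref{RH} and Lemma~\ref{slice}, the Fourier transform of
$\pi_{g-1}^*H_x\psi$ equals $C\beta(x)\beta(\by)$. Therefore,
\[
\beta(x')\,H_x\psi=\beta(x)\,H_{x'}\psi
\]
for almost all $x,x'$. By Theorem~\ref{main}, $\psi$ has a nonzero component in
some $\cH_{\beta'}$. Then $\beta(x')\beta'(x)=\beta(x)\beta'(x')$, so
$\beta'=\pm\beta$. Since $\cH_\beta\simeq\cH_{-\beta}$, the theorem is proved. \qed

\section{Applications}
\label{applications}

In this section $N\ge2$ is arbitrary.

\subsection{Norms of Hecke operators}
\begin{thm}
\label{norm}
Let $z$ be a disc coordinate on $X$ and $0<k<N$. Then
\[
\|H_{k,z}\|=\prod_{j=0}^{k-1}\frac{j!}{(N-1-j)!}\cdot
\Bigl(\frac{1-|z|^2}{|dz|}\Bigr)^{k(N-k)} .
\]
All these norms are attained on a common nonnegative eigenfunction. Its oper is
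the uniformizing oper $\der_z^N$.
\end{thm}

\begin{proof}
The right-hand side is $\beta_k^0$, see \eqref{fuchs}. It is an upper bound by
Theorem~\ref{main} and Proposition~\ref{decay}(i).

Fix $x\in X$. The operator $H_x+H_x^*$ is compact and self-adjoint, and it has a
positive kernel. So its norm is an eigenvalue with a nonnegative eigenfunction.
The nonnegative functions in this finite-dimensional eigenspace form a nonzero
closed pointed cone. The commuting operators $H_{k,y}$ preserve this cone. By the
Perron--Frobenius theorem, they have a common eigenvector in it. Its eigenvalues
$\beta_k(y)$ are strictly positive, since the kernels are positive. By
Proposition~\ref{decay}(i), $\beta_k=\beta_k^0$. Finally,
$\der_z^N(1-|z|^2)^{N-1}=0$.
\end{proof}

\subsection{Half-densities on the moduli stack}
Let $E_u$, $u\in Y$, be a family of bundles that is versal at every point. The
bundles need not be stable. Let $\varphi$ be a smooth section of
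$|K_Y|^2\otimes|\cK|^{-1}$ with compact support. Integrating $\varphi$ over the
set of $u$ with $E_u\simeq E$, we formally obtain a half-density $\varphi_M$ on
$M$. The square integrability of half-densities of this kind was conjectured by
Braverman and Kazhdan \cite{BK2}.

\begin{cor}
The integral $\varphi_M$ converges absolutely almost everywhere, and
$\varphi_M\in\cH$.
\end{cor}

\begin{proof}
Every bundle is a subsheaf of finite colength of a stable bundle. So \eqref{L1}
holds near every point of $Y$. Hence
$\int_Y|\psi(E_u)\,\varphi(u)|\le C\|\psi\|$ for all $\psi\in\cH$. The claim
follows from Fubini's theorem and duality.
\end{proof}

\begin{thebibliography}{ALTZ}

\bibitem[ALTZ]{ALTZ} A.~Alexandrov, S.~Leurent, Z.~Tsuboi, A.~Zabrodin,
\emph{The master $T$-operator for the Gaudin model and the KP hierarchy},
Nuclear Phys. B \textbf{883} (2014), 173--223.

\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld, \emph{Quantization of Hitchin's
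integrable system and Hecke eigensheaves}, preprint.

\bibitem[BK1]{BK1} A.~Braverman, D.~Kazhdan, \emph{Some examples of Hecke algebras
for two-dimensional local fields}, Nagoya Math. J. \textbf{184} (2006), 57--84.

\bibitem[BK2]{BK2} A.~Braverman, D.~Kazhdan, \emph{Automorphic functions on moduli
spaces of bundles on curves over local fields: a survey}, Proceedings of the
International Congress of Mathematicians, 2022.

\bibitem[D]{D} V.~Drinfeld, \emph{Two-dimensional $l$-adic representations of the
fundamental group of a curve over a finite field and automorphic forms on
$GL(2)$}, Amer. J. Math. \textbf{105} (1983), 85--114.

\bibitem[EFK1]{EFK1} P.~Etingof, E.~Frenkel, D.~Kazhdan, \emph{An analytic version
of the Langlands correspondence for complex curves}, Proc. Sympos. Pure Math.
\textbf{103.2} (2021), 137--202.

\bibitem[EFK2]{EFK2} P.~Etingof, E.~Frenkel, D.~Kazhdan, \emph{Hecke operators and
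analytic Langlands correspondence for curves over local fields}, Duke Math. J.
\textbf{172} (2023), 2015--2071.

\bibitem[EFK3]{EFK3} P.~Etingof, E.~Frenkel, D.~Kazhdan, \emph{Analytic Langlands
correspondence for $PGL_2$ on $\mathbb P^1$ with parabolic structures over local
fields}, Geom. Funct. Anal. \textbf{32} (2022), 725--831.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Real projective structures on Riemann
surfaces}, Compositio Math. \textbf{48} (1983), 223--269.

\bibitem[F]{F} E.~Frenkel, \emph{Affine algebras, Langlands duality and Bethe
ansatz}, XIth International Congress of Mathematical Physics (Paris, 1994),
Int. Press, 1995, 606--642.

\bibitem[FL]{FL} W.~Fulton, R.~Lazarsfeld, \emph{On the connectedness of degeneracy
loci and special divisors}, Acta Math. \textbf{146} (1981), 271--283.

\bibitem[HC]{HC} Harish-Chandra, \emph{Fourier transforms on a semisimple Lie
algebra I}, Amer. J. Math. \textbf{79} (1957), 193--257.

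\bibitem[H]{H} N.~Hitchin, \emph{Stable bundles and integrable systems}, Duke
Math. J. \textbf{54} (1987), 91--114.

\bibitem[KP]{KP} S.~Karp, K.~Purbhoo, \emph{Universal Pl\"ucker coordinates for the
Wronski map and positivity in real Schubert calculus}, arXiv:2309.04645.

\bibitem[Kl]{Kl} D.~Klyuev, \emph{Analytic Langlands correspondence for $PGL_2(\C)$
on a genus one curve with parabolic structures}, preprint, 2023.

\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Notes on motives in finite characteristic},
Progr. Math. \textbf{270} (2009), 213--247.

\bibitem[Lan]{Lan} H.~Lange, \emph{Zur Klassifikation von Regelmannigfaltigkeiten},
Math. Ann. \textbf{262} (1983), 447--459.

\bibitem[Lau]{Lau} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke
Math. J. \textbf{57} (1988), 647--671.

\bibitem[MTV]{MTV} E.~Mukhin, V.~Tarasov, A.~Varchenko, \emph{Schubert calculus and
representations of the general linear group}, J. Amer. Math. Soc. \textbf{22}
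(2009), 909--940.

\bibitem[R]{R} L.~Rybnikov, \emph{A proof of the Gaudin Bethe ansatz conjecture},
Int. Math. Res. Not. (2020), 8766--8785.

\bibitem[St]{St} E.~Stein, \emph{Singular Integrals and Differentiability
Properties of Functions}, Princeton University Press, 1970.

\bibitem[T]{T} J.~Teschner, \emph{Quantisation conditions of the quantum Hitchin
system and the real geometric Langlands correspondence}, Geometry and Physics,
vol.~I, Oxford University Press, 2018, 347--375.

\end{thebibliography}

\end{document}
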